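\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tilt}{tilt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp Estimates for Ginzburg--Landau Vortices]{Sharp Volume and Weak $L^2$ Estimates for\\ Ginzburg--Landau Vortices in Higher Dimensions}
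\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be any solution of the complex Ginzburg--Landau equation in dimension $n\geq3$ with $|u|\le1$ and energy at most $\Lambda|\log\eps|$, and let $V$ be its vortex set. We prove the interior estimate $\Vol(B_r(V))\le Cr^2$ on every scale $r\ge\eps$, and show that the tube $B_r(V)$ carries energy at most $C\log(2r/\eps)$. We also prove that, after a harmonic phase is removed, $\nabla u$ is locally bounded in $L^{2,\infty}$. The constants are independent of $\eps$ and polynomial in $\Lambda$. The straight vortex shows that all three estimates are sharp, and the last one is the endpoint of the known uniform $W^{1,p}$ bounds.

These results follow from a packing estimate which controls every moment of the multiplicity of the vortices. Its proof rests on a logarithmic Pohozaev inequality with sharp constant, which shows that the energy divided by $r^{n-2}\log(r/\eps)$ is almost monotone outside a small set.
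\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns solutions $u:B_2\subseteq\R^n\to\C$, with $n\ge3$ and $0<\eps\le10^{-2}$, of the Ginzburg--Landau equation
\begin{equation}\label{e:GL}
\eps^2\Delta u+(1-|u|^2)u=0,\qquad |u|\le1,
\end{equation}
whose energy satisfies, for some $\Lambda\ge1$,
\begin{equation}\label{e:energy}
E_\eps(u;B_2)\equiv\int_{B_2}\frac{|\nabla u|^2}{2}+\frac{(1-|u|^2)^2}{4\eps^2}\le\Lambda|\log\eps|.
\end{equation}
No minimality or stability is assumed. The bound $|u|\le 1$ comes from the maximum principle in the usual boundary value problems. For a fixed $\beta\in(0,1)$, the vortex set of $u$ is $V\equiv\{|u|\le\beta\}$. By the work of Lin--Rivi\`ere \cite{LR} and Bethuel--Brezis--Orlandi \cite{BBO}, as $\eps\to0$ these sets subconverge to the support of a stationary rectifiable $(n-2)$-varifold.

Less is known about $V$ on scales which tend to zero with $\eps$. The clearing-out theorem of \cite{LR,BBO} and a covering argument give
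\begin{equation}\label{e:old}
\Vol\big(B_r(V)\cap B_1\big)\le C\Lambda\,\frac{|\log\eps|}{\log(2r/\eps)}\,r^2 .
\end{equation}
This has the right order when $r\ge\eps^\alpha$ for a fixed $\alpha<1$. At the other extreme, the uniform bound on the potential energy \cite{BBO,BOS} gives the right order when $r\approx\eps$. In between, for instance at $r=\eps|\log\eps|$, both arguments lose an unbounded factor. Our first aim is to remove this loss on all scales.

Our second aim is the optimal uniform bound on the gradient. Around a straight vortex $|\nabla u|$ behaves like the inverse of the distance to a plane of codimension two, so the best one can expect is a bound in the weak space $L^{2,\infty}$. Under suitable boundary conditions, uniform $W^{1,p}$ bounds for $p<\frac n{n-1}$ were proved in \cite{LR,BBO}. For minimizers in dimension three, Bourgain--Brezis--Mironescu \cite{BBM} obtained interior bounds for all $p<2$. See also \cite{BOS} for local estimates on general solutions, and \cite{FWW} for the range $p<2$ for Landau--de Gennes minimizers. Lorentz spaces were brought into the subject by Lin and Rivi\`ere \cite{LR}, and in the plane Serfaty--Tice \cite{ST} proved $L^{2,\infty}$ estimates by the vortex ball construction. To our knowledge, the endpoint estimate for solutions in dimension $n\ge3$ has remained open. We prove it here.

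The obstacle to both aims is the same. The monotone quantity of the equation is $r^{2-n}E_\eps(u;B_r(x))$, whereas the number of vortices in $B_r(x)$ is measured by this quantity divided by $\log(r/\eps)$. Monotonicity therefore leaves room for more and more vortices to appear as $r$ decreases.

\begin{definition}
For $x\in B_{3/2}$ and $3\eps\le r\le\frac18$, the \emph{multiplicity} at $x$ down to scale $r$ is
\[
m(x,r)\equiv\sup_{r\le s\le1/8}\ \frac{E_\eps(u;B_s(x))}{s^{n-2}\log(s/\eps)} .
\]
\end{definition}

The monotonicity formula only gives $m(x,3\eps)\le C\Lambda|\log\eps|$. Nor is the multiplicity quantized: Pigati--Stern \cite{PS} showed that the limit varifold can have any density in $\{1\}\cup[2,\infty)$. Our main estimate says that all moments of $m$ are nevertheless uniformly bounded.

\subsection{Results for the Vortex Set}

\begin{theorem}[Packing Estimate]\label{t:packing}
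Let $u$ satisfy \eqref{e:GL} and \eqref{e:energy}. For each $p\ge0$ there are $C(n,\beta,p)$ and $q(n,p)$ such that every family of disjoint balls $B_{r_i}(x_i)$ with $x_i\in V\cap B_{3/2}$ and $3\eps\le r_i\le\frac18$ satisfies
\[
\sum_i m(x_i,r_i)^p\,r_i^{n-2}\le C\Lambda^q .
\]
\end{theorem}

For balls of equal radii this gives the sharp form of \eqref{e:old}, together with a bound on the energy near $V$.

\begin{theorem}[Volume and Energy of Tubes]\label{t:tubes}
Let $u$ satisfy \eqref{e:GL} and \eqref{e:energy}. There are $C(n,\beta)$ and $q(n)$ such that for all $\eps\le r\le1$
\[
\Vol\big(B_r(V)\cap B_1\big)\le C\Lambda^q r^2,\qquad E_\eps\big(u;B_r(V)\cap B_1\big)\le C\Lambda^q\log(2r/\eps).
\]
\end{theorem}

\subsection{Results for the Gradient}

Recall that $\|f\|_{L^{2,\infty}}^2=\sup_{h>0}h^2\Vol\{|f|>h\}$. A solution without vortices can store energy $|\log\eps|$ in a smooth phase, see Section \ref{ss:examples}. This is the only obstruction to a uniform bound.

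\begin{theorem}[Weak $L^2$ Estimate]\label{t:weak}
Let $u$ satisfy \eqref{e:GL} and \eqref{e:energy}. There are $C(n)$, $q(n)$ and a harmonic function $\Phi:B_1\to\R$ such that
\[
\|\nabla(e^{-i\Phi}u)\|_{L^{2,\infty}(B_1)}\le C\Lambda^q .
\]
Moreover, $\|\nabla u\|_{L^{2,\infty}(B_1)}\le C\Lambda^q+C\|\nabla u\|_{L^1(B_2)}$.
\end{theorem}

\begin{remark}
In the Dirichlet problems of \cite{LR,BBO} the $L^1$ norm of $\nabla u$ is uniformly bounded. There, $\nabla u$ itself is bounded in $L^{2,\infty}_{\rm loc}$.
\end{remark}

\subsection{Outline of the Proofs}

Rescale so that $\eps=1$, and let $\Theta(x,r)$ be the monotone density. We would like $\Theta/\log r$ to be nondecreasing, that is, $r\partial_r\Theta\ge\Theta/\log r$. The constant $1$ matters here, since any smaller one would let the multiplicity grow like a power of $|\log\eps|$.

The density drop $r\partial_r\Theta$ is made of potential energy and radial energy. On most balls it is much smaller than $\Theta$. In Section \ref{s:approx} we show, with the second moment argument of Naber--Valtorta \cite[Section 6]{NV}, that on such a ball the energy is $L^2$-close to an $(n-2)$-plane $P$. When the center $x$ is averaged along $P$, the radial energy becomes the energy tangential to $P$. The inequality we want then takes the form
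\begin{equation}\label{e:outline}
\text{energy}\ \le\ \log r\cdot\big(2\cdot\text{potential energy}+\text{tangential energy}\big)+\text{lower order terms}.
\end{equation}

We prove \eqref{e:outline} in Section \ref{s:pohozaev} by splitting the energy into $\log r$ frequency bands. Near a thin tube of total degree $\kappa$, each band has energy $\pi\kappa^2$ per unit area. A Pohozaev identity across the tube equates $\pi\kappa^2$ with the bracket in \eqref{e:outline}. In the plane this identity is that of Brezis--Merle--Rivi\`ere \cite{BMR}, and degree, potential energy and density drop are compared in a related way in \cite{PS}. In higher dimensions the bending of the tube creates an error which is a priori as large as the main term. We bound this error by the tangential energy that can be saved by choosing a new plane on each small subcube. These savings telescope over the scales, so the error is small on most of them.

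In Section \ref{s:covering} we deduce that from scale $R$ to scale $\sqrt R$ the ratio $\Theta/\log r$ increases by at most $(\log R)^{-a}$, outside a set of relative content $(\log R)^{-a}$. Both errors are summable along $R,R^{1/2},R^{1/4},\dots$, and on the exceptional set the ratio can at worst double. An induction on scales in Section \ref{s:proofs} then gives the main theorems.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}

Put $k\equiv n-2$. Until Section \ref{ss:final} we rescale so that $\eps=1$. Every ball we consider is assumed to lie at distance at least $1$ from the boundary of the domain, so that $|\nabla u|\le C$ on it. We write
\[
W=\tfrac14(1-|u|^2)^2,\qquad e=\tfrac12|\nabla u|^2+W,\qquad \mu=e\,dx,\qquad \lambda=\mathbf 1_V\,dx .
\]
Enlarging $V$, we may assume that $\beta$ is larger than a dimensional constant close to $1$. The notation $A\lesssim B$ means $A\le C(n,\beta)B$. For example, $\mathbf 1_V\lesssim W$. Constants in exponents depend only on $n$ unless stated otherwise, and ``$t$ large'' means larger than a constant depending on $n,\beta$.

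A set $U$ has \emph{density at most $E$} if $\mu(B_s(x))\le Es^k$ for all $B_s(x)\subseteq U$. For a plane $P$, we write $\nabla_Pu$ for the derivatives tangent to $P$, and we identify linear planes with their orthogonal projections. Products of derivatives of $u$ are scalar products in $\C=\R^2$.

\subsection{Monotonicity and Clearing-Out}

The stress-energy tensor $T=eI-\nabla u\otimes\nabla u$ is divergence free:
\begin{equation}\label{e:stress}
\int T:\nabla X=0\qquad\text{for all compactly supported Lipschitz vector fields }X.
\end{equation}
Let $\phi(z)=(1-|z|^2)_+^2$ and
\[
\Theta(x,r)\equiv r^{-k}\int\phi\Big(\frac{y-x}r\Big)\,d\mu(y),\qquad D(x,r)\equiv r\,\partial_r\Theta(x,r).
\]
With $z=(y-x)/r$, the choice $X=\phi(z)(y-x)$ and the identity $\tr T=ke+2W$ give the monotonicity formula
\begin{equation}\label{e:mono}
D(x,r)=r^{-k}\int\Big(2\phi(z)W+4(1-|z|^2)_+|z\cdot\nabla u|^2\Big)dy\ \ge0 .
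\end{equation}
Since $r^{k+4}\Theta(x,r)=\int(r^2-|y-x|^2)_+^2\,d\mu$, we have
\begin{equation}\label{e:compare}
r^{k+4}\Theta(x,r)\le s^{k+4}\Theta(x',s)\qquad\text{if }B_r(x)\subseteq B_s(x').
\end{equation}
Also $r^{-k}\mu(B_{r/2}(x))\lesssim\Theta(x,r)\le r^{-k}\mu(B_r(x))$ and $r|\nabla_x\Theta(x,r)|\lesssim r^{-k}\mu(B_r(x))$. In particular $B_{7R/8}(x)$ has density at most $C\Theta(x,R)$.

The following is the only result on the Ginzburg--Landau equation that our proofs take from the literature.

\begin{theorem}[Clearing-Out \cite{LR,BBO}; see also {\cite[Section 1.2]{PS}}]
There are $\eta_0(n,\beta),r_0(n,\beta)>0$ such that $\mu(B_r(x))\ge\eta_0r^k\log r$ whenever $|u(x)|\le\beta$ and $r\ge r_0$.
\end{theorem}

By the gradient bound, $W\gtrsim1$ on a ball of definite radius around each point of $V$. Hence for some $\eta(n,\beta)>0$
\begin{equation}\label{e:clear}
\mu(B_r(x))\ge\eta\, r^k\log r\qquad\text{for all }x\in V,\ r\ge1 .
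\end{equation}

\subsection{Current and Vorticity}

We use the standard objects of \cite{LR,BBO}. The current $j=\operatorname{Im}(\bar u\,du)$ satisfies $d^*j=0$. Fix a smooth function $\varrho$ on $[0,1]$ with $\varrho(s)=1/s$ for $s\ge\beta^2$, and put
\[
J=\varrho(|u|^2)\,j,\qquad\omega=dJ,\qquad\gamma=j-J .
\]
Outside $V$ the form $J$ is the differential of the phase of $u$. Thus
\begin{equation}\label{e:omega}
dj=\omega+d\gamma,\qquad|\omega|\lesssim\mathbf 1_V,\qquad|\gamma|\lesssim\sqrt W\,|\nabla u| .
\end{equation}
In particular $|\gamma|^2\lesssim W$ and $|\gamma|\lesssim e$. With $w=1-|u|^2$, the energy not carried by $j$ is measured by
\[
f\equiv W+|\nabla u|^2-|j|^2=W+\tfrac14|\nabla w|^2+w|\nabla u|^2,\qquad\nu\equiv f\,dx .
\]
Since $|u|\le 1$, the matrix $\nabla u\otimes\nabla u-j\otimes j$ is nonnegative, and
\begin{equation}\label{e:f}
0\le e-\tfrac12|j|^2\le f,\qquad|\nabla u\otimes\nabla u-j\otimes j|\le f,\qquad|du-iuj|^2\le f .
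\end{equation}

Let $\mathcal G=(dd^*+d^*d)^{-1}$ be the Newtonian potential on forms. The operator $K=d^*\mathcal G$ has a smooth kernel homogeneous of degree $1-n$. The operator $\cR=d^*\mathcal Gd$ is bounded on $L^2$, and its kernel is $O(|x|^{-n})$ away from the origin.

\begin{lemma}\label{l:hodge}
Let $\alpha\in L^1(B_{2r})$ be a $1$-form with $d^*\alpha=0$ and $d\alpha=\varpi+d\gamma$, where $\varpi$ is a measure. Let $\chi\in C_c^\infty(B_{2r})$ be a standard cutoff equal to $1$ on $B_{7r/4}$. Then on $B_{3r/2}$
\[
\alpha=K(\chi\varpi)+\cR(\chi\gamma)+h,\qquad|h|\lesssim r^{-n}\int_{B_{2r}}\big(|\alpha|+|\gamma|\big),
\]
where $h=-d\mathcal G\langle d\chi,\alpha\rangle+K\big(d\chi\wedge(\alpha-\gamma)\big)$.
\end{lemma}

\begin{proof}
Insert $d(\chi\alpha)=\chi\varpi+d(\chi\gamma)+d\chi\wedge(\alpha-\gamma)$ into $\chi\alpha=d\mathcal Gd^*(\chi\alpha)+d^*\mathcal Gd(\chi\alpha)$. The sources of $h$ vanish on $B_{7r/4}$.
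\end{proof}

\subsection{Two-Sided Bounds for $\nu$}

\begin{lemma}\label{l:nu_local}
For concentric balls $B_r\subseteq B_{2r}$ with $r\ge1$ the following hold.
\begin{enumerate}
\item $\nu(B_r)\lesssim\int_{B_{2r}}W+r^{-2}\mu(B_{2r})$.
\item If $B_{2r}\cap V=\emptyset$, then $\nu(B_r)\lesssim r^{-2}\big(1+r^{-k}\mu(B_{2r})\big)\mu(B_{2r})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff between $B_r$ and $B_{3r/2}$. Testing $-\Delta w+2|u|^2w=2|\nabla u|^2$ with $\chi^2w$ gives
\begin{equation}\label{e:w}
\int\chi^2\big(\tfrac12|\nabla w|^2+2|u|^2w^2\big)\le2\int\chi^2w|\nabla u|^2+2\int|\nabla\chi|^2w^2 .
\end{equation}
Hence $\nu(B_r)\lesssim\int_{B_{3r/2}}(W+|\nabla u|^4)$. Let $\xi$ be a cutoff between $B_{3r/2}$ and $B_{2r}$. As $|u|\le1$, integration by parts gives
\[
\int\xi^4|\nabla u|^4\lesssim\int\xi^4|\nabla^2u|^2+r^{-2}\mu(B_{2r})\lesssim\int\xi^4|\Delta u|^2+r^{-2}\mu(B_{2r}).
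\]
Since $|\Delta u|^2\le4W$, this proves (1).

For (2), let $\vartheta$ be the phase of $u$ on $B_{2r}$. It solves $\dv(|u|^2\nabla\vartheta)=0$, and $|u|^2$ is uniformly close to $1$. The interior $L^4$ estimate for small $L^\infty$ perturbations of the Laplacian in divergence form \cite{Me} gives $\int_{B_{3r/2}}|\nabla\vartheta|^4\lesssim r^{-n}\mu(B_{2r})^2$. Moreover $2w|\nabla u|^2\le\frac14|\nabla w|^2+2w|\nabla\vartheta|^2$. Absorbing terms in \eqref{e:w}, we get $\nu(B_r)\lesssim\int_{B_{3r/2}}(|\nabla\vartheta|^4+r^{-2}W)$, which proves (2).
\end{proof}

The upper bound in the next lemma is proved by the covering argument of \cite{BBO,BOS}.

\begin{lemma}\label{l:nu}
Let $R\ge3$, $m\ge1$ and $\Theta(x_0,R)\le m\log R$. Then $\nu(B_{R/2}(x_0))\lesssim m^2R^k$. If $x_0\in V$, then also $\nu(B_{R/4}(x_0))\gtrsim m^{-n}R^k$.
\end{lemma}

\begin{proof}
Let $x_0=0$ and $t=\log R$. For the upper bound we may assume $t$ large, because $\nu\le2\mu$. For $x\in V\cap B_{3R/4}$ we have $\Theta(x,R/8)\lesssim mt$, so there is $r_x\in[R^{1/2},R^{2/3}]$ with $D(x,20r_x)\lesssim m$. By \eqref{e:mono}, Lemma \ref{l:nu_local}(1) and \eqref{e:clear},
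\[
\nu(B_{5r_x}(x))\lesssim m\,r_x^k\lesssim\frac mt\,\mu(B_{r_x}(x)).
\]
By Vitali's lemma, the $\sqrt R$-neighborhood of $V\cap B_{3R/4}$ has $\nu$-measure $\lesssim m^2R^k$. Cover the rest of $B_{R/2}$ by balls of radius $\sqrt R/2$ whose doubles miss $V$ and have bounded overlap. Lemma \ref{l:nu_local}(2) bounds its measure by $CR^{-1}(mt)^2R^k\lesssim m^2R^k$.

For the lower bound, apply Lemma \ref{l:hodge} to $j$ on $B_{R/4}$. By \eqref{e:mono}, for $x\in B_{R/4}$,
\[
\int_{B_{R/4}}|x-y|^{-k}d\lambda(y)\lesssim\int_0^{R/4}D(x,2r)\frac{dr}r+R^{-k}\mu(B_{R/4})\lesssim mt .
\]
The convolution of $|x|^{1-n}$ with itself is $C|x|^{-k}$, so $\|K(\chi\omega)\|_{L^2}^2\lesssim mt\,\lambda(B_{R/4})$. Using \eqref{e:clear}, \eqref{e:omega} and \eqref{e:f}, we obtain for $1\le\rho\le R/8$
\[
\rho^k\log\rho\lesssim\mu(B_\rho)\lesssim mt\,\nu(B_{R/4})+mt\,\rho^nR^{-2}.
\]
Take $\rho=cR/\sqrt m$ with $c$ small. If $\rho\ge\sqrt R$, the last term is absorbed and $\nu(B_{R/4})\gtrsim\rho^k/m$. Otherwise $R\lesssim m$, and the trivial bound $\nu(B_{R/4})\gtrsim1$ suffices.
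\end{proof}

\subsection{Examples}\label{ss:examples}

Let $u$ be the planar radial vortex of degree one with parameter $\eps$, extended constantly along a $k$-plane $P$. Then $V$ is a tube of radius comparable to $\eps$, and $|\nabla u|$ is comparable to $(\eps+\dist(\cdot,P))^{-1}$. So the dependence on $r$ in Theorem \ref{t:tubes} is optimal, and $L^{2,\infty}$ cannot be replaced by any smaller Lorentz space $L^{2,s}$ in Theorem \ref{t:weak}.

The plane wave $u=(1-\eps^2\xi^2)^{1/2}\exp(i\xi x_1)$ with $\xi^2=|\log\eps|$ satisfies \eqref{e:GL} and \eqref{e:energy} with bounded $\Lambda$, while its gradient is unbounded in $L^1$. Hence the phase $\Phi$ cannot be omitted.

\section{$L^2$-Approximation of the Energy by Planes}\label{s:approx}

Let $L=10n$, and define the averaged density drop
\[
\cD(x,r)\equiv r^{-k}\int_{B_{Lr}(x)}D(y,4Lr)\,d\mu(y).
\]
The next theorem says that if a ball has energy of order $t$ and density drop of order $1$, then its tilt and its squared distance from some $k$-plane, integrated against the energy, are of order $1$. The use of the covariance matrix is taken from \cite[Section 6]{NV}. We need polynomial constants, so we prove the required nondegeneracy directly rather than by compactness.

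\begin{theorem}[$L^2$-Approximation]\label{t:approx}
Let $t$ be large, $1\le M\le t^{1/10}$ and $B=B_r(x_0)$. Assume that $5LB$ has density at most $Mt$, that $\mu(B)\ge tr^k/M$, and that $\cD(x_0,r)\le Mt$. Then there is an affine $k$-plane $P$ with
\begin{equation}\label{e:flat}
\int_{LB}\Big(W+|\nabla_Pu|^2+r^{-2}\dist(\cdot,P)^2\,e\Big)\lesssim M^6r^k,
\end{equation}
and every hyperplane $Z$ satisfies
\begin{equation}\label{e:nondeg}
\int_{2B}|\nabla_Zu|^2\gtrsim M^{-3}\,t\,r^k .
\end{equation}
\end{theorem}

\begin{proof}
We only use \eqref{e:stress} and \eqref{e:mono}, which survive a rescaling if $W$ is rescaled like $e$. So let $r=1$. Let $\bar\mu$ be $\mu|_{LB}$ normalized to a probability measure, with barycenter $\bar x$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of its covariance matrix, with eigenvectors $v_i$. For each $y$,
\[
\int|(y-x)\cdot\nabla u(y)|^2d\bar\mu(x)\ge\sum_i\lambda_i|\partial_{v_i}u(y)|^2 .
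\]
Integrating over $y\in LB$ and using \eqref{e:mono},
\begin{equation}\label{e:cov}
\int_{LB}\Big(W+\sum_i\lambda_i|\partial_{v_i}u|^2\Big)\lesssim\int D(x,4L)\,d\bar\mu(x)\le M^2 .
\end{equation}

We first prove \eqref{e:nondeg}. Some ball $B'$ of radius $\frac14$ has $\mu(B'\cap B)\gtrsim t/M$. Choose $x\in B'\cap B$ with $D(x,4L)\lesssim M^2$. Then $\Theta(x,1)\gtrsim t/M$, and $D(x,1)\lesssim M^2$ by \eqref{e:mono}. Let $\Sigma$ be the reflection across $Z$ and $g=W+|\nabla_Zu|^2$. Entry by entry, $|T-e\Sigma|\lesssim\sqrt{eg}$. For $X=\phi(y-x)\Sigma(y-x)$ we have
\[
\int e\,\Sigma:\nabla X=\int\dv\big(\phi(y-x)(y-x)\big)\,d\mu=2\Theta(x,1)-D(x,1)\gtrsim t/M .
\]
Thus \eqref{e:stress} gives $t/M\lesssim(Mt\int_{2B}g)^{1/2}$. Since $\int_{2B}W\lesssim M^2$, this is \eqref{e:nondeg}.

Now let $P=\bar x+\operatorname{span}(v_1,\dots,v_k)$. Half of $\bar\mu$ lies within distance $h=\sqrt{6\lambda_k}$ of a $(k-1)$-plane. If $h\le1$, this part of $LB$ is covered by $Ch^{1-k}$ balls of radius $h$, so $t/M\lesssim Mth$. Hence $\lambda_k\gtrsim M^{-4}$, and \eqref{e:cov} bounds the first two terms of \eqref{e:flat}. Finally, \eqref{e:cov} and \eqref{e:nondeg} with $Z=v_n^\perp$ give $\lambda_{k+1}\lesssim M^5/t$. Therefore $\int_{LB}\dist(\cdot,P)^2d\mu\le2\lambda_{k+1}\mu(LB)\lesssim M^6$.
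\end{proof}

We record one consequence of such an estimate. Suppose that a ball $B$ of radius $r$ satisfies $\mu(B)\le Mtr^k$ and $\int_B\dist(\cdot,P)^2d\mu\le Mr^n$. Since $P$ has codimension two, the Cauchy--Schwarz inequality with the weight $r^{-2}\dist(\cdot,P)^2+t^{-1}$ gives
\begin{equation}\label{e:L1}
\int_B|j|\lesssim(M\log t)^{1/2}r^{n-1}.
\end{equation}

\section{The Logarithmic Pohozaev Inequality}\label{s:pohozaev}

Here is the precise form of \eqref{e:outline}. The reader may think of $A$ as the projection onto $P$.

\begin{theorem}[Logarithmic Pohozaev Inequality]\label{t:pohozaev}
There is $a_2(n)\in(0,\frac1{10})$ such that the following holds when $t=\log r$ is large and $M=t^{a_2}$. Assume that $B_{4r}$ has density at most $Mt$, and that for some affine $k$-plane $P$
\[
\int_{B_{4r}}\Big(W+|\nabla_Pu|^2+r^{-2}\dist(\cdot,P)^2e\Big)\le Mr^k .
\]
Let $\zeta$ be supported in $B_r$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le M/r$. Let $A$ be a field of nonnegative symmetric matrices on $B_{4r}$ with $|A|+r|\nabla A|\le t$, which has at least $k$ eigenvalues $\ge1$ at each point of $\supp\zeta$. Then
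\[
\int\zeta^2d\mu\le t\int\zeta^2\big(2W+A:\nabla u\otimes\nabla u\big)+t^{1-a_2}r^k .
\]
\end{theorem}

\subsection{Frequency Bands and the Gain in Tilt}

Fix a real radial $\psi^0\in C_c^\infty(B_1)$ such that $\psi=\Delta\psi^0$ satisfies $\int_0^\infty|\hat\psi(s\xi)|^2\frac{ds}s=1$ for $\xi\ne0$. Write $\psi_s=s^{-n}\psi(\cdot/s)$, and likewise $\psi^0_s$. By Plancherel's theorem, $\|\alpha\|_{L^2}^2=\int_0^\infty\|\psi_s*\alpha\|_{L^2}^2\frac{ds}s$. Since $d^*j=0$,
\begin{equation}\label{e:band}
\psi_s*j=b_s-s^2d^*d(\psi_s^0*\gamma),\qquad b_s\equiv-s^2d^*(\psi^0_s*\omega)=-s^2d^*d(\psi^0_s*J).
\end{equation}
We will use the bounds
\begin{equation}\label{e:band_bounds}
|b_s(x)|\lesssim s^{1-n}\lambda(B_s(x)),\qquad\int_0^\infty\|s^2d^*d(\psi_s^0*\alpha)\|_{L^2}^2\frac{ds}s\lesssim\|\alpha\|_{L^2}^2 .
\end{equation}

For a set $Q$ let $\tilt(Q)=\min_\Pi\int_Q|\nabla_\Pi u|^2$, where $\Pi$ ranges over linear $k$-planes. Given $t$, let $Q(x,\ell)$ be the axis-parallel cube of center $x$ and side $12\ell$, divided into $\lceil t^2\rceil^n$ equal subcubes $Q'$. Define the \emph{gain}
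\[
G(x,\ell)\equiv\tilt(Q(x,\ell))-\sum_{Q'}\tilt(Q')\ \ge0 .
\]

\begin{lemma}\label{l:matrix}
Let $P$ be a linear $k$-plane, and let $v\in P$, $v'\perp P$ be unit vectors. For each cube $Q'$,
\[
\Big(\int_{Q'}\partial_vu\cdot\partial_{v'}u\Big)^2\le4\mu(Q')\Big(\int_{Q'}|\nabla_Pu|^2-\tilt(Q')\Big).
\]
\end{lemma}

\begin{proof}
Let $S=\int_{Q'}\nabla u\otimes\nabla u$, which we may assume is nonzero. Rotating $v$ towards $v'$ by an angle $\theta$ changes $\tr(PS)$ by at most $S(v,v')\sin2\theta+\theta^2\tr S$. For $\theta=-S(v,v')/\tr S\in[-\frac12,\frac12]$ this is at most $-S(v,v')^2/(2\tr S)$. Finally $\tr S\le2\mu(Q')$.
\end{proof}

\subsection{The Energy of One Band}

Fix $0\le\sigma\in C_c^\infty(B_1)$ with $\int\sigma=1$, and let $\sigma_{x,\ell}=\sigma((\cdot-x)/\ell)$. Put $c_0=1/(8n^2)$.

\begin{lemma}\label{l:band}
There is $a_1(n)\in(0,\frac1{10n})$ such that the following holds for $t$ large and $H=t^{a_1}$. Assume that $\log\ell\ge t/H$, that $B_{15L\ell}(x)$ has density at most $Ht$, that $B_{2\ell}(x)$ meets $V$, and that
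\begin{equation}\label{e:good}
\cD(x,3\ell)\le Ht,\qquad G(x,\ell)\le t^{-1/2}\ell^k .
\end{equation}
Then for $s=t^{-c_0}\ell$ and every linear $k$-plane $\Pi$,
\[
\frac12\int\sigma_{x,\ell}|b_s|^2\le\int\sigma_{x,\ell}\big(2W+|\nabla_\Pi u|^2\big)+H^{-1}\ell^k .
\]
\end{lemma}

\begin{proof}
We divide lengths by $\ell$, and the measures $\mu,\nu,\lambda$ and $W\,dx$ by $\ell^k$. Then $s=t^{-c_0}$, and we set $\delta=s^{4n}=t^{-1/(2n)}$. In this proof $A\preceq B$ and $A=O(B)$ mean $|A|\lesssim H^CB$. The exponent $C$ does not depend on $a_1$, so for small $a_1$ such factors are beaten by any fixed power of $t$. Note that $\ell\ge\exp(\sqrt t)$ exceeds every power of $t$.

\emph{Step 1: the plane.} By \eqref{e:clear}, Theorem \ref{t:approx} applies to $B_3(x)$ with $M=CH$. It gives a plane $P'$, which must meet $B_4(x)$. Let $\Pi'$ be its direction, and let $\Pi_Q$ attain $\tilt(Q)$ for $Q=Q(x,1)$. Since $B_6(x)\subseteq Q\subseteq B_{3L}(x)$, the $k$ smallest eigenvalues of $\int_Q\nabla u\otimes\nabla u$ are $\preceq1$, and by \eqref{e:nondeg} the other two are $\succeq t$. As $\int_Q|\nabla_{P'}u|^2\preceq1$, it follows that $|\Pi'-\Pi_Q|^2\preceq1/t$. Rotating $P'$ about a point of $B_4(x)$, we get a plane $P$ parallel to $\Pi_Q$ with
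\begin{equation}\label{e:step1}
\int_{B_{30}(x)}\big(W+\dist(\cdot,P)^2e\big)+\int_Q|\nabla_Pu|^2\preceq1 .
\end{equation}
The set $V\cap B_{29}(x)$ lies within distance $\delta$ of $P$. Otherwise, by \eqref{e:clear}, a ball of radius $\delta/2$ would contribute $\succeq\delta^nt=t^{1/2}$ to \eqref{e:step1}.

Use coordinates $(z,y)\in\R^k\times\R^2$ with $P=\{y=0\}$ and with origin at the projection of $x$, so that $|x|\le3$. Put $\sigma_0(z)=\sigma_{x,1}(z,0)$.

\emph{Step 2: the vorticity.} On $\{|z|\le15,\ |y|\le15\}$ the form $\omega$ is closed, is supported in $\{|y|\le\delta\}$, and has mass $\preceq1$. Its integral over a slice $\{z=\text{const}\}$ is therefore a constant $2\pi\kappa$ with $|\kappa|\preceq1$. Let $\theta$ be the polar angle of $y$, and put $j_0=\kappa\,d\theta$ and $\omega_0=dj_0=2\pi\kappa\,\delta_P\,dy_1\wedge dy_2$. We claim that, componentwise,
\begin{equation}\label{e:flatnorm}
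\Big|\int\xi\,(\omega-\omega_0)\Big|\preceq\delta\,\|\nabla\xi\|_{L^\infty}\qquad\text{for }\xi\in C_c^\infty(B_{15}).
\end{equation}
At this cost we may replace $\xi$ by $\xi(z,0)$. The $dy_1\wedge dy_2$ component then vanishes. Any other component $\omega_{ab}$ omits a normal index $i$. Multiplying $\partial_i\omega_{ab}+\partial_a\omega_{bi}+\partial_b\omega_{ia}=0$ by $y_i\,\xi(z,0)$ and integrating by parts proves the claim.

Let $b_s^0=\psi_s*j_0=-s^2d^*(\psi_s^0*\omega_0)$. It depends only on $y$, and Plancherel's theorem in $\R^2$ gives
\[
\int_{\R^2}|b_s^0|^2dy=\kappa^2\int_{\R^2}|\hat\psi(0,s\xi)|^2\frac{d\xi}{|\xi|^2}=2\pi\kappa^2 .
\]
On $B_1(x)$ both $b_s$ and $b_s^0$ vanish for $|y|>2s$, and $|b_s-b_s^0|\preceq\delta s^{-n}\le s$ by \eqref{e:flatnorm}. Hence
\begin{equation}\label{e:step2}
\frac12\int\sigma_{x,1}|b_s|^2=\pi\kappa^2\int\sigma_0\,dz+O(s).
\end{equation}

\emph{Step 3: the solution on a shell.} Let $\Omega=\{|z|\le1,\ s/2\le|y|\le s\}$. Apply Lemma \ref{l:hodge} on $B_{10}$ to $\alpha=j-j_0$ and $\varpi=\omega-\omega_0$. In the present units $\|\gamma\|_{L^1(B_{10})}\lesssim Ht/\ell$, and Lemma \ref{l:nu_local}(2) on balls of radius $s/20$ gives
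\[
\nu\big(B_{10}\cap\{|y|\ge s/4\}\big)\lesssim(s\ell)^{-2}(Ht)^2 .
\]
Both quantities are smaller than any power of $1/t$. Using the $L^2$ bound of $\cR$ for the part of $\gamma$ in $\{|y|\ge s/4\}$, and the kernel bound for the rest, we get $\|\cR(\chi\gamma)\|_{L^2(\Omega)}\le s$. By \eqref{e:L1} we have $|h|\preceq1$. By \eqref{e:flatnorm}, with the kernel of $K$ cut off to $\{|y|\le s/4\}$, we have $|K(\chi\varpi)|\preceq\delta s^{-n}\le1$ on $\Omega$. Since $\Vol(\Omega)\lesssim s^2$, we conclude that $\|j-j_0\|_{L^2(\Omega)}\preceq s$, while $\|j_0\|_{L^2(\Omega)}\preceq1$. Writing $\rho=|y|$, it follows from \eqref{e:f} that
\begin{equation}\label{e:step3}
\int_\Omega\Big|e-|\partial_\rho u|^2-\frac{\kappa^2}{2\rho^2}\Big|\preceq s .
\end{equation}

\emph{Step 4: the Pohozaev identity.} Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The field $X=\sigma_0(z)\chi_0(\rho/s)\,y$ is supported in $Q$, and \eqref{e:stress} reads
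\begin{equation}\label{e:step4}
\int\sigma_0\chi_0\big(2W+|\nabla_Pu|^2\big)=\int\sigma_0\frac\rho s|\chi_0'|\big(e-|\partial_\rho u|^2\big)+\int\chi_0\,(y\cdot\nabla_yu)\cdot(\nabla\sigma_0\cdot\nabla_zu).
\end{equation}
By \eqref{e:step3}, the first term on the right is $\pi\kappa^2\int\sigma_0\,dz+O(s)$.

For the second, let $g(Q')=\int_{Q'}|\nabla_Pu|^2-\tilt(Q')$. As $P$ is parallel to $\Pi_Q$, we have $\sum g(Q')=G(x,1)\le t^{-1/2}$. The coefficient $\chi_0\,y\otimes\nabla\sigma_0$ is $C$-Lipschitz and bounded by $C|y|$. Freeze it at the center $(z_{Q'},y_{Q'})$ of each subcube. By Lemma \ref{l:matrix}, the term is at most a constant times
\[
\sum_{Q'}|y_{Q'}|\,\mu(Q')^{1/2}g(Q')^{1/2}+t^{-2}\mu(Q)\lesssim t^{-1/4}\Big(\int_Q(|y|^2+t^{-4})\,d\mu\Big)^{1/2}+\frac Ht\preceq t^{-1/4}.
\]

On the left of \eqref{e:step4} we use $\sigma_0\chi_0\le\sigma_{x,1}+Cs$ and \eqref{e:step1}. Moreover $\int_{Q'}|\nabla_Pu|^2\le\int_{Q'}|\nabla_\Pi u|^2+g(Q')$, so freezing $\sigma_{x,1}$ on each subcube gives
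\[
\int\sigma_{x,1}|\nabla_Pu|^2\le\int\sigma_{x,1}|\nabla_\Pi u|^2+O(t^{-1/2}).
\]
Together with \eqref{e:step2}, this proves the lemma with error $CH^Ct^{-c_0}$. For $a_1$ small this is at most $H^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:pohozaev}}

Let $H=t^{a_1}$ and $N=H^{1/6}$, and take $a_2<a_1$. Call a quantity \emph{negligible} if it is $\lesssim M^CN^{-1/2}\,t\,r^k$, with $C$ independent of $a_2$. It suffices to prove the inequality with a negligible error, and then to choose $a_2$ small. Since $a_1<\frac1{10n}$, the quantities $N^n(\log t)\,r^k$ and $N^4t^{1/2}(\log t)\,r^k$ are negligible.

By Lemma \ref{l:nu_local}(1), $\lambda(B_{2r})\lesssim\nu(B_{2r})\lesssim Mr^k$. So by \eqref{e:f} we need only estimate
\[
\frac12\int\zeta^2|j|^2=\frac12\int_0^\infty\|\psi_s*(\zeta j)\|_{L^2}^2\frac{ds}s .
\]

\emph{Step 1: reduction to $b_s$.} By \eqref{e:L1}, the scales $s\ge r/N$ contribute $\lesssim(r/N)^{-n}\|\zeta j\|_{L^1}^2\lesssim MN^n(\log t)\,r^k$. For $s\le r/N$ we have $\|\psi_s*(\zeta j)-\zeta\,\psi_s*j\|_{L^2}\lesssim(Ms/r)\|j\|_{L^2(B_{2r})}$. Hence \eqref{e:band} and \eqref{e:band_bounds} give
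\[
\int_0^{r/N}\|\psi_s*(\zeta j)-\zeta b_s\|_{L^2}^2\frac{ds}s\lesssim\big(M^3N^{-2}t+M\big)r^k .
\]
As $\|\zeta j\|_{L^2}^2\lesssim Mtr^k$, up to a negligible error it remains to bound $\frac12\int_0^{r/N}\int\zeta^2|b_s|^2\,dx\frac{ds}s$.

\emph{Step 2: the smallest scales.} Let $s_0=\exp(t/N)$. Call a ball $B_s(x)$ with $x\in B_r$ and $s\le s_0$ \emph{heavy} if $\lambda(B_s(x))>N^{1/2}s^k$. If it is not heavy, then
\[
|b_s(x)|^2\lesssim\min(s^2,N^{1/2})\,s^{-n}\lambda(B_s(x)).
\]
Such pairs $(x,s)$ contribute $\lesssim N^{1/2}(t/N)\lambda(B_{2r})$, which is negligible. By Vitali's lemma there are disjoint heavy balls $B^i$, of radii $s_i$, such that each heavy ball lies in some $5B^i$. Then $\sum s_i^k\lesssim MN^{-1/2}r^k$. Since $b_s(x)$ depends only on $J|_{B_s(x)}$, \eqref{e:band_bounds} shows that the heavy pairs contribute at most
\[
C\sum_i\int_{5B^i}|J|^2\lesssim Mt\sum_is_i^k,
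\]
which is also negligible.

\emph{Step 3: a rough bound.} For $x\in B_{2r}$ and $s_0\le\rho\le r/2$, Lemma \ref{l:nu} with $m=MN$ gives $\lambda(B_\rho(x))\lesssim(MN)^2\rho^k$. Hence for $s_0\le s\le r/N$ and $E\subseteq B_{3r/2}$,
\begin{equation}\label{e:rough}
\int_E|b_s|^2\lesssim(MN)^2\lambda(B_s(E)).
\end{equation}
In particular the scales $rt^{-6}\le s\le r/N$ are negligible.

\emph{Step 4: most balls are good.} Let $s_0\le s\le rt^{-6}$ and $\ell=t^{c_0}s\le rt^{-5}$. We measure sets of pairs $(x,\ell)$, with $x\in B_r$, by $\ell^{-2}dx\,\frac{d\ell}\ell$. If $B_{2\ell}(x)$ misses $V$, then $b_s=0$ on $B_\ell(x)$. For the other pairs $\mu(B_{3\ell}(x))\gtrsim t\ell^k/N$, so by Fubini's theorem they have measure $\lesssim MNt\,r^k$. Call one of them \emph{good} if \eqref{e:good} holds, and \emph{bad} otherwise.

By Fubini's theorem and the definition of $D$,
\[
\iint\cD(x,3\ell)\,\ell^{-2}dx\frac{d\ell}\ell\lesssim\int_{B_{2r}}\Theta(y,r)\,d\mu(y)\lesssim(Mt)^2r^k .
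\]
So the first condition in \eqref{e:good} fails on a set of measure $\lesssim M^2H^{-1}t\,r^k$. For the second condition, put
\[
\mathcal K(\ell)=(12\ell)^{-n}\int_{\R^n}\tilt\big(Q(x,\ell)\cap B_{4r}\big)\,dx .
\]
Then $0\le\mathcal K\le\int_{B_{4r}}|\nabla_Pu|^2\le Mr^k$. Since $\tilt$ is superadditive,
\[
(12\ell)^{-n}\int_{B_r}G(x,\ell)\,dx\le\mathcal K(\ell)-\mathcal K(\ell/\lceil t^2\rceil).
\]
The integral of the right side against $d\ell/\ell$ telescopes, and is $\lesssim M(\log t)\,r^k$. So the second condition fails on a set of measure $\lesssim Mt^{1/2}(\log t)\,r^k$.

\emph{Step 5: summation.} We have $\int\ell^{-n}\sigma_{x,\ell}\,dx=1$, and on $B_\ell(x)$ both $\zeta^2$ and $A$ oscillate by $\lesssim t^{-4}$. By \eqref{e:rough} and the density bound, the errors caused by these oscillations below are negligible, even after integration in $s$. Thus we must bound
\[
\int_{s_0}^{rt^{-6}}\int\zeta^2(x)\Big(\frac12\int\sigma_{x,\ell}|b_s|^2\Big)\ell^{-n}dx\,\frac{ds}s .
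\]
By Step 3 the bracket is always $\lesssim(MN)^4\ell^k$. Since $H=N^6$, Step 4 shows that the bad pairs are negligible. For a good pair with $x\in\supp\zeta$, choose a $k$-plane $\Pi$ with $A(x)\ge\Pi$. Lemma \ref{l:band} bounds the bracket by
\[
\int\sigma_{x,\ell}\big(2W+A(x):\nabla u\otimes\nabla u\big)+H^{-1}\ell^k .
\]
The last term contributes $\lesssim MNH^{-1}t\,r^k$ in total, which is negligible. For each $s$, the first term contributes at most $\int\zeta^2(2W+A:\nabla u\otimes\nabla u)$, up to the oscillation errors. Since $\log s$ ranges over an interval of length less than $t$, the theorem follows. \qed

\section{The Covering Lemma}\label{s:covering}

\begin{lemma}[Covering Lemma]\label{l:covering}
There is $a(n)>0$ such that the following holds when $t=\log R$ is large and $1\le m\le t^a$. Let $Z\subseteq V$ be contained in a ball of radius $R$, and assume that each $x\in Z$ satisfies
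\[
\frac{\Theta(x,R)}{\log R}\le m,\qquad\frac{\Theta(x,\sqrt R)}{\log\sqrt R}>m+t^{-a}.
\]
Then $Z$ is covered by at most $t^{-a}R^{k/2}$ balls of radius $\sqrt R$.
\end{lemma}

\begin{proof}
Put $M=t^a$, $H=t^{a_2/7}$, $\delta=t^{-a_2/2}$ and $\rho=R/t$, where $a<a_2/7$ is chosen at the end. Fix $x_0\in Z$. By \eqref{e:compare} and monotonicity,
\begin{equation}\label{e:top}
\Theta(x,r)\le(1+C/t)\,mt\qquad\text{for }x\in B_{10\rho}(x_0),\ r\le R/2 .
\end{equation}
In particular $B_{10\rho}(x_0)$ has density at most $CMt$. All balls in Steps 1--3 lie in it.

\emph{Step 1: the mass of high multiplicity.} Let $\xi$ be a cutoff between $B_{2\rho}(x_0)$ and $B_{3\rho}(x_0)$. Let $F$ be nondecreasing, equal to $0$ below $m+\frac1{3M}$ and to $1$ above $m+\frac2{3M}$, with $F'\lesssim M$ and $|F''|\lesssim M^2$. For $\frac t2\le\tau\le\tau_1\equiv t-2\log t$ write $r=\exp\tau\le\rho/t$, and define
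\[
\Psi(\tau)=\int\xi(x)\,F\Big(\frac{\Theta(x,r)}\tau\Big)d\mu(x).
\]
By \eqref{e:top}, $\Psi(\tau_1)=0$. We will show that
\begin{equation}\label{e:Psi}
\Psi(t/2)\lesssim M^6H^{-1}t\rho^k .
\end{equation}
Let $g=\xi F'(\Theta(\cdot,r)/\tau)$, so that $0\le g\lesssim M$. Then $\tau\Psi'=\int g\,(D-\Theta/\tau)\,d\mu$. With $z=(x-y)/r$, put
\[
\Theta_g(y)=r^{-k}\int\phi(z)\,g(x)\,d\mu(x),\qquad S(y)=r^{-k}\int4(1-|z|^2)_+\,z\otimes z\ g(x)\,d\mu(x).
\]
Both are nonnegative, and $|S|+r|\nabla S|\lesssim M^2t$. Choose a partition of unity $\sum\zeta_i^2=1$, with $\zeta_i$ supported in $B_r(y_i)$ and $|\nabla\zeta_i|\lesssim1/r$, where the $y_i$ form a lattice of spacing comparable to $r$. By \eqref{e:mono} and Fubini's theorem,
\begin{equation}\label{e:Xi}
\tau\Psi'(\tau)=\sum_i\Xi_i,\qquad\Xi_i\equiv\int\zeta_i^2\big(2W\Theta_g+S:\nabla u\otimes\nabla u\big)-\frac1\tau\int\zeta_i^2\,g\,\Theta\,d\mu .
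\end{equation}

If $g=0$ on $B_r(y_i)$, then $\Xi_i\ge0$, and we discard $i$. Otherwise $\Theta(x,r)\ge\tau$ at some $x\in B_r(y_i)$, so $\mu(B_{2r}(y_i))\ge tr^k/2$. There are $\lesssim M(\rho/r)^k$ such indices, and each has $\Xi_i\ge-CM^3tr^k$. Call $i$ \emph{good} if $\cD(y_i,2r)\le Ht$, and let $n_b(\tau)$ be the number of remaining indices. By bounded overlap,
\begin{equation}\label{e:nb}
\int_{t/2}^{\tau_1}n_b(\tau)\,r^kd\tau\lesssim\frac1{Ht}\int_{B_{4\rho}(x_0)}\int_{t/2}^{\tau_1}D(x,8Lr)\,d\tau\,d\mu(x)\lesssim M^2H^{-1}t\rho^k .
\end{equation}

\emph{Step 2: the weights on a good ball.} For good $i$, Theorem \ref{t:approx} with parameter $H$ gives a plane $P$ such that
\begin{equation}\label{e:flat_i}
\int_{B_{10r}(y_i)}\big(W+|\nabla_Pu|^2+r^{-2}\dist(\cdot,P)^2e\big)\lesssim H^6r^k .
\end{equation}
Let $\cT$ be the convex set $B_{3r}(y_i)\cap\{\dist(\cdot,P)\le\delta r\}$. By \eqref{e:flat_i},
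\begin{equation}\label{e:off}
\mu\big(B_{3r}(y_i)\cap\{\dist(\cdot,P)\ge\delta r/2\}\big)\lesssim H^6\delta^{-2}r^k\le\delta tr^k .
\end{equation}
Let $v$ be a unit vector tangent to $P$. Then $|Tv-ev|\le|\nabla u||\nabla_Pu|$, and the integral of this over $B_{4r}(y_i)$ is $\lesssim(MtH^6)^{1/2}r^k\le\delta tr^k$. For $y\in B_{3r}(y_i)$, we apply \eqref{e:stress} to $X=\phi(z)v$ and to $X=\phi(z)(z\cdot v)v$. This gives
\begin{equation}\label{e:two}
r|\partial_v\Theta(y,r)|+\Big|\Theta(y,r)-r^{-k}\int4(1-|z|^2)_+(z\cdot v)^2d\mu(x)\Big|\lesssim\delta t .
\end{equation}
In the normal directions we have $r|\nabla\Theta|\lesssim Mt$. So on $\cT$ the oscillation of $\Theta(\cdot,r)$ is $\lesssim M\delta t$, and that of $g$ is $\lesssim M^3\delta$. By \eqref{e:off} and \eqref{e:two}, on $\cT\cap B_r(y_i)$ the three functions $g\Theta$, $\Theta_g$ and $S(v,v)$ therefore differ from one and the same constant by $\lesssim M^4\delta t$. Thus there is a number $E_i\le CM^2t$ such that on this set, for all unit $v$ tangent to $P$,
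\begin{equation}\label{e:Ei}
\Theta_g\ge E_i,\qquad S(v,v)\ge E_i,\qquad g\Theta\le E_i+CM^4\delta t .
\end{equation}

\emph{Step 3: the Pohozaev inequality on a good ball.} Let $\zeta$ be $\zeta_i$ times a cutoff which is $1$ within distance $\delta r/2$ of $P$ and $0$ beyond distance $\delta r$. By \eqref{e:off} and \eqref{e:Ei},
\[
\frac1\tau\int\zeta_i^2g\Theta\,d\mu\le\frac{E_i}\tau\int\zeta^2d\mu+CM^5\delta tr^k .
\]
We claim that $\Xi_i\ge-CM^5\delta tr^k$. This is clear if $E_i\le\delta t$. Otherwise let $A=S/E_i$. By \eqref{e:Ei} and the min-max principle, $A$ has $k$ eigenvalues $\ge1$ on $\supp\zeta$. Also $|A|+r|\nabla A|\lesssim M^2/\delta$ and $r|\nabla\zeta|\lesssim1/\delta$. Since $M$, $H^6$ and $1/\delta$ are all $o(\tau^{a_2})$, Theorem \ref{t:pohozaev} applies on $B_{4r}(y_i)$ with $\tau$ in place of $t$. It yields
\[
\int\zeta_i^2\big(2W\Theta_g+S:\nabla u\otimes\nabla u\big)\ge E_i\int\zeta^2\big(2W+A:\nabla u\otimes\nabla u\big)\ge\frac{E_i}\tau\int\zeta^2d\mu-CM^2t^{1-a_2}r^k ,
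\]
and the claim follows. Summing in \eqref{e:Xi},
\[
\tau\Psi'(\tau)\ge-CM^6\delta t\rho^k-CM^3t\,n_b(\tau)\,r^k .
\]
We divide by $\tau$, integrate, and use \eqref{e:nb}. As $\delta\le1/H$, this proves \eqref{e:Psi}.

\emph{Step 4: counting balls.} Let $x\in Z\cap B_\rho(x_0)$. On the ball of radius $M^{-3}\sqrt R$ around $x$, the function $\Theta(\cdot,\sqrt R)$ varies by $\lesssim tM^{-2}$. So the integrand of $\Psi(t/2)$ equals $1$ there. By \eqref{e:clear}, this ball has $\mu$-measure $\gtrsim tM^{-3k}R^{k/2}$. Hence, by \eqref{e:Psi}, a $\sqrt R$-separated subset of $Z\cap B_\rho(x_0)$ has $\lesssim M^{3k+6}H^{-1}\rho^kR^{-k/2}$ points.

The set $B_{R/4}(Z)$ is covered by boundedly many balls $B_{R/2}(x)$ with $x\in Z$, so its $\mu$-measure is $\lesssim MtR^k$. By \eqref{e:clear} again, $Z$ is covered by $\lesssim M(R/\rho)^k$ balls $B_\rho(x_0)$ with $x_0\in Z$. Altogether $CM^{3k+7}H^{-1}R^{k/2}$ balls of radius $\sqrt R$ cover $Z$. For $a$ small this number is at most $t^{-a}R^{k/2}$.
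\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

\subsection{The Induction on Scales}

\begin{proposition}\label{p:packing}
For each $p\ge0$ there are $C_0(n,\beta,p)$ and $q(n,p)$ with the following property. Let $m\ge1$ and $R\ge3$. Let $B_{r_i}(x_i)$ be disjoint balls with $3\le r_i\le R$, whose centers lie in $V$ and in a common ball of radius $R$. Assume that $\Theta(x_i,R)\le m\log R$ for all $i$. Then
\[
\sum_im_i^p\,r_i^k\le C_0m^qR^k,\qquad\text{where }\ m_i\equiv\max\Big\{1,\sup_{r_i\le r\le R}\frac{\Theta(x_i,r)}{\log r}\Big\}.
\]
\end{proposition}

\begin{proof}
Here implicit constants may depend on $p$. Let $b=(n+2+p)/a$ and $q=(b+1)(p+n)+2$. Let $t_*=t_{**}m^b$, where $t_{**}(n,\beta,p)$ is a large constant. Put $t=\log R$, $t_l=2^{-l}t$ and $R_l=\exp t_l$, and let $l_*\ge0$ be the first index with $t_{l_*}<t_*$. We argue by induction on $\lceil\log_2t\rceil$, for all $m$ at once. When $t<t_{**}$ we have $l_*=0$, and the argument below does not use the inductive hypothesis.

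Set $m^{(0)}=m$ and $m^{(l+1)}=m^{(l)}+t_l^{-a}$ for $l<l_*$. If $t_{**}$ is large, then $m^{(l)}\le2m$ for $l\le l_*$, and $2m\le t_l^a$ for $l<l_*$. For $l<l_*$, let $I_l$ be the set of $i$ such that $r_i\le R_{l+1}$ and
\[
\Theta(x_i,R_{l'})\le m^{(l')}t_{l'}\ \text{ for all }l'\le l,\qquad\Theta(x_i,R_{l+1})>m^{(l+1)}t_{l+1}.
\]
Let $U=\bigcup B_{R/4}(x_i)$. It is covered by boundedly many of the balls $B_{R/2}(x_i)$, so $\nu(U)\lesssim m^2R^k$ by Lemma \ref{l:nu}.

Suppose first that $i$ belongs to no $I_l$. Then $\Theta(x_i,R_l)\le2mt_l$ for all $l\le l_*$ with $R_l\ge r_i$. By monotonicity, $m_i\le\max(4m,2mt_*)=2mt_*$. Lemma \ref{l:nu} gives $r_i^k\lesssim m_i^n\,\nu(B_{r_i/4}(x_i))$. So these indices contribute at most
\begin{equation}\label{e:regular}
C(mt_*)^{p+n}\nu(U)\le Ct_{**}^{p+n}m^qR^k .
\end{equation}

Now fix $l<l_*$. For $i\in I_l$, Lemma \ref{l:nu} gives $\nu(B_{R_l/4}(x_i))\gtrsim m^{-n}R_l^k$. Hence these centers are covered by $\lesssim m^{n+2}(R/R_l)^k$ balls of radius $R_l$. Applying Lemma \ref{l:covering} in each of them, we cover the centers by
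\[
\lesssim m^{n+2}\,t_l^{-a}\,(R/R_{l+1})^k
\]
balls of radius $R_{l+1}$. By monotonicity, $\Theta(x_i,r)\le4m\log r$ for $i\in I_l$ and $R_{l+1}\le r\le R$. So the inductive hypothesis applies in each of these balls, with $R_{l+1}$ and $4m$ in place of $R$ and $m$. This replacement decreases $m_i$ by a factor of at most $4m$. Therefore
\[
\sum_{l<l_*}\sum_{i\in I_l}m_i^pr_i^k\lesssim m^{n+2+p}\,C_0(4m)^qR^k\sum_{l<l_*}t_l^{-a}\lesssim4^q\,t_{**}^{-a}\,C_0m^qR^k .
\]
The implicit constants do not depend on $t_{**}$ or $C_0$. Choose $t_{**}$ so that this sum is at most $\frac12C_0m^qR^k$, and then $C_0$ so that \eqref{e:regular} is too. This closes the induction.
\end{proof}

\subsection{Proof of Theorems \ref{t:packing} and \ref{t:tubes}}\label{ss:final}

Let $u$ satisfy \eqref{e:GL} and \eqref{e:energy}. Rescale to $\eps=1$ and take $R=1/(4\eps)$. For $x\in B_{6R}$, which corresponds to $B_{3/2}$, we have $\Theta(x,R)\le C\Lambda\log R$. Also $\mu(B_s(x))\lesssim s^k\Theta(x,2s)$, so the multiplicities in Theorem \ref{t:packing} are $\lesssim m_i$. Covering $B_{6R}$ by boundedly many balls of radius $R$, we obtain Theorem \ref{t:packing} from Proposition \ref{p:packing}.

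In Theorem \ref{t:tubes} we may assume that $3\eps\le r\le\frac1{24}$. Indeed, larger radii are covered by \eqref{e:energy}, and smaller ones by the case $r=3\eps$. Take a maximal disjoint family of balls $B_r(x_i)$ centered in $V\cap B_{3/2}$. Then the balls $B_{3r}(x_i)$ cover $B_r(V)\cap B_1$. Each has volume $Cr^n$ and energy at most $m(x_i,r)(3r)^k\log(3r/\eps)$. Theorem \ref{t:packing} with $p=0$ and $p=1$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{t:weak}}

Fix $\beta=\beta(n)$, rescale as above, and restrict $\lambda$ to $B_{6R}$. By Lemma \ref{l:nu}, $\lambda(\R^n)\lesssim\nu(B_{6R})\lesssim\Lambda^2R^k$. Let
\[
\lambda^*(x)=1+\sup_{s>0}s^{-k}\lambda(B_s(x)).
\]
Take a maximal disjoint family of balls $B_3(x_i)$ centered in $V\cap B_{6R}$. The balls $B_6(x_i)$ cover this set, and Lemma \ref{l:nu} gives $\lambda^*\lesssim m_i^2+\Lambda^2$ on $B_6(x_i)$. By Proposition \ref{p:packing} with $p=4$, for some $q(n)$,
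\begin{equation}\label{e:moment}
\int(\lambda^*)^2d\lambda\lesssim\Lambda^qR^k .
\end{equation}

Let $I\lambda=|x|^{1-n}*\lambda$, and for $l\ge0$ let $\lambda^l$ be the restriction of $\lambda$ to $\{2^l\le\lambda^*<2^{l+1}\}$. Then $\lambda^l(B_s)\lesssim2^ls^k$ for every ball $B_s$. Following Hedberg \cite{He}, we split the integral at distance $\rho$:
\[
I\lambda^l\lesssim\rho\,\mathcal M\lambda^l+2^l\rho^{-1},
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Optimizing in $\rho$ gives $(I\lambda^l)^2\lesssim2^l\mathcal M\lambda^l$. By the weak $(1,1)$ inequality, $\|I\lambda^l\|_{L^{2,\infty}}^2\lesssim2^l\lambda^l(\R^n)$. The $L^{2,\infty}$ quasinorm is equivalent to a norm, so by the Cauchy--Schwarz inequality and \eqref{e:moment},
\[
\|I\lambda\|_{L^{2,\infty}}\lesssim\sum_l\big(2^l\lambda^l(\R^n)\big)^{1/2}\lesssim\big(\Lambda^qR^k\big)^{1/2}.
\]

Apply Lemma \ref{l:hodge} to $j$ on $B_{6R}$. We have $|K(\chi\omega)|\lesssim I\lambda$ and $\|\cR(\chi\gamma)\|_{L^2}^2\lesssim\nu(B_{6R})$. Returning to the original variables, enlarging $q$ and using \eqref{e:f}, we find
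\begin{equation}\label{e:almost}
\|j-h\|_{L^{2,\infty}(B_1)}+\|du-iuj\|_{L^2(B_1)}\lesssim\Lambda^q,\qquad\sup_{B_1}|h|\lesssim\|\nabla u\|_{L^1(B_2)} .
\end{equation}
This proves the second estimate of the theorem.

For the first, the formula for $h$ shows that on $B_{9/8}$ we have $d^*h=0$ and $dh=d^*\mathcal G(d\chi\wedge\omega)$. Hence $\|dh\|_{C^1(B_{9/8})}\lesssim\int_{B_{3/2}}|\omega|\lesssim\Lambda^2$. The Poincar\'e lemma gives a primitive of $dh$ on $B_{9/8}$ with the same $C^1$ bound. Subtracting the differential of the Newtonian potential of its codifferential, we obtain $h'$ with $dh'=dh$, $d^*h'=0$ and $|h'|\lesssim\Lambda^2$. Thus $h-h'=d\Phi$ with $\Phi$ harmonic, and
\[
|\nabla(e^{-i\Phi}u)|\le|du-iuj|+|j-h|+|h'| .
\]
The theorem now follows from \eqref{e:almost}. \qed

\end{document}
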